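\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\Nm}{Nm}

\title[Five shifted values of a binary quadratic form]{The integral Hasse principle for five shifted values of a binary quadratic form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $k$-tuples conjecture for a binary quadratic form $f$ predicts that a set of $k$ integers without congruence obstruction has infinitely many translates consisting of values of $f$. We prove it for $k\leq5$ for all positive definite forms whose discriminant lies in an explicit set of positive density. This set contains $-q$ for every prime $q\equiv23\bmod24$. The proof is unconditional. It combines Hilbert reciprocity, the Green--Tao theorem and the action of the units of a real quadratic field.
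\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $f$ be a positive definite integral binary quadratic form and let $h_1,\dots,h_k$ be distinct integers. We study the system
\begin{equation}\label{system}
f(x_i,y_i)=n+h_i\qquad(i=1,\dots,k).
\end{equation}
The shifts $h_i$ are \emph{admissible} for $f$ if (\ref{system}) has a solution in $\Z_p$ for every prime $p$. In its qualitative form, the $k$-tuples conjecture says that (\ref{system}) is then soluble in integers for infinitely many $n$. A quantitative version for $f=x^2+y^2$ is due to Freiberg, Kurlberg and Rosenzweig \cite{FKR}. For other forms see Heimrath \cite{Heimrath}.

Answering a question of Littlewood, Hooley \cite{Hooley} proved the qualitative conjecture for $f=x^2+y^2$ and $k\leq3$. An elementary proof with a lower bound appears in \cite{tuples}. We know of no published result that covers all admissible sets of size four or five for any form $f$.

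Under Schinzel's hypothesis, one can solve such systems by making the relevant cofactors prime and applying reciprocity. This method is due to Colliot-Th\'el\`ene and Sansuc \cite{CTS}, and Gundlach \cite{Gundlach} applied it to integral points. For rational points, the Green--Tao theorem can replace the hypothesis when all factors are linear \cite{HSW}. However, this leaves a large denominator in $n$.

We settle the case $k=5$ for a positive proportion of discriminants.

\begin{mtheorem}\label{main1}
Let $D\equiv7\bmod8$ be positive and squarefree. Assume that
\begin{itemize}
\item[a)] $D$ has no prime factor below $170$, or
\item[b)] $D$ is a prime congruent to $23$ modulo $24$.
\end{itemize}
Let $f$ be a positive definite form of discriminant $-D$ and let $h_1<\dots<h_5$ be admissible for $f$. Then there are infinitely many $n$ such that $f$ represents $n+h_1,\dots,n+h_5$ and no other integer between $n+h_1$ and $n+h_5$.
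\end{mtheorem}
\begin{proof}
See Corollary \ref{final}.
\end{proof}

The first example is $x^2+xy+6y^2$. The conjecture for $k<5$ follows for the same forms (Remark \ref{smaller}). For the remaining odd fundamental discriminants we need a stronger local assumption at the primes dividing $2D$.

\begin{mtheorem}\label{main2}
Let $D\equiv3\bmod4$ be positive and squarefree, let $f$ be a positive definite form of discriminant $-D$, and let $h_1<\dots<h_5$ be integers. Assume that for some $n$ every $n+h_i$ is coprime to $D$ and congruent modulo $D$ to a value of $f$. If $D\equiv3\bmod8$, assume also that the $h_i$ have the same parity. Then the conclusion of Theorem \ref{main1} holds.
\end{mtheorem}
\begin{proof}
See Corollary \ref{final}.
\end{proof}

For instance, this applies to $x^2+xy+y^2$ and any five shifts that are congruent modulo $6$. We do not settle the case $k=5$ for $x^2+y^2$, and we obtain no useful lower bound for the number of $n$.

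Two successive quadratic substitutions for $n$ turn four of the $n+h_i$ into norms identically. The first is the duplication formula of an elliptic curve. Substitutions of this kind were used by Mestre \cite{Mestre} and, together with Pell equations, by Grechuk and Agbanwa \cite{GA}. Reciprocity can obstruct the first substitution for a given triple of shifts, but we show that it cannot do so for all triples. The fifth number becomes an even quartic polynomial, and we parametrize norm values of it by a two-dimensional torus. Denominators on this torus are removed with units of a real quadratic field, by adapting the method of Gupta and Murty \cite{GM} and Heath-Brown \cite{HB} for primitive roots.

\section{Preliminaries}

Throughout, $D\equiv3\bmod4$ is positive and squarefree, and $F:=\Q(\sqrt{-D})$. The words \emph{split}, \emph{inert} and \emph{ramified} refer to $F$ unless another field is named. A \emph{norm} is a number $x^2+Dy^2$ with $x,y\in\Q$.

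For a place $v$ of $\Q$ let $\chi_v(a):=(a,-D)_v$ be the Hilbert symbol and let $N_v\subseteq\Q_v^\times$ be its kernel. Thus $\chi_\infty$ is the sign, $\chi_p$ is trivial for split $p$, and $\chi_p(a)=(-1)^{v_p(a)}$ for inert $p$. For $p\mid D$ it is the Legendre symbol on units. We have $\prod_v\chi_v(a)=1$ for $a\in\Q^\times$, and $a$ is a norm if and only if it lies in every $N_v$.

\begin{lemma}\label{dirichlet}
Let $S$ be a finite set of primes containing those dividing $D$, and let $g_p\in\Q_p^\times$ for $p\in S$. There are infinitely many numbers $g=\pm d/p_0$, with $d$ a positive $S$-unit and $p_0\notin S$ a split prime, that are as close as we wish to $g_p$ for all $p\in S$.
\end{lemma}
\begin{proof}
Let $d:=\prod_{p\in S}p^{v_p(g_p)}$ and $e:=\prod_{p\in S}\chi_p(d/g_p)$. By Dirichlet's theorem there are infinitely many primes $p_0$ close to all the units $ed/g_p$. As $\prod_{p\in S}\chi_p(-1)=-1$, they satisfy $\prod_{p\in S}\chi_p(p_0)=1$. Hence $\chi_{p_0}(p_0)=1$, so $p_0$ splits. Take $g:=ed/p_0$.
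\end{proof}

We use three deeper results.

\begin{theorem}[Green, Tao and Ziegler, \cite{GT,GT2,GTZ}]\label{greentao}
Consider finitely many linear polynomials in $\Z[X,Y]$ whose homogeneous parts are pairwise non-proportional and are all positive at some real point. If their product has no fixed prime divisor, then they take prime values simultaneously at some point of $\Z^2$.
\end{theorem}

\begin{theorem}[Murty and Murty, \cite{MM}]\label{murty}
Let $E/\Q$ be a finite Galois extension and let $C$ be a conjugacy class of its Galois group that lies in an abelian subgroup of index $2$. Then the primes with Frobenius class $C$ satisfy the Bombieri--Vinogradov estimate, with every level of distribution below $1/2$, for the moduli $d$ with $E\cap\Q(e^{2\pi i/d})=\Q$.
\end{theorem}

\begin{theorem}[Siegel and Mahler, {\cite[Theorem IX.4.3]{Silverman}}]\label{siegel}
Let $P\in\Q[X]$ be separable of degree at least $3$ and let $S$ be a finite set of primes. Then $P(w)$ is a square for only finitely many $S$-integers $w$.
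\end{theorem}

\section{A quadratic substitution}

In this section $h_1,\dots,h_5$ are distinct integers in any order. We construct a substitution that takes care of three of them, and then study it at each place.

\subsection{Construction}

\begin{definition}
A \emph{frame} for $h_1,h_2,h_3$ over $\Q$ or $\Q_p$ is a tuple $(c,\gamma_1,\gamma_2,\gamma_3)$ with $c\neq0$ and
\[
D(\gamma_i^2-\gamma_j^2)=c(h_i-h_j)\qquad(1\leq i,j\leq3).
\]
\end{definition}

In particular $\gamma_i+\gamma_j\neq0$ for $i\neq j$. Given a frame, put
\[
t(s):=\frac{s^2+D\gamma_1^2}{c}-h_1,\qquad k_i:=D\gamma_1^2+c(h_i-h_1)\quad(1\leq i\leq5).
\]
The $k_i$ are distinct, and
\begin{equation}\label{subst}
c\,(t(s)+h_i)=s^2+k_i\ \text{ for }i\leq5,\qquad k_i=D\gamma_i^2\ \text{ for }i\leq3.
\end{equation}
\emph{Rescaling} by $\rho\neq0$ replaces $(c,\gamma_i,s)$ by $(\rho^2c,\rho\gamma_i,\rho s)$. It multiplies $k_i$ by $\rho^2$ and does not change $t(s)$.

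\begin{lemma}\label{param}
Let $b_i:=x+h_iy$ and assume $yb_1b_2b_3\neq0$. Then
\[
c=Dyb_1b_2b_3,\qquad\gamma_i=\tfrac12(b_ib_j+b_ib_l-b_jb_l)\quad(\{i,j,l\}=\{1,2,3\})
\]
is a frame. Conversely, given a frame, let $\Pi:=\prod_{i<j}(\gamma_i+\gamma_j)$. There is a pair $(x,y)$ with
\[
y=\frac c{D\Pi},\qquad b_i=\frac1{\gamma_j+\gamma_l},
\]
and it yields the given frame rescaled by $1/\Pi$.
\end{lemma}
\begin{proof}
In the first part, $\gamma_i+\gamma_j=b_ib_j$ and $\gamma_i-\gamma_j=b_ly(h_i-h_j)$. In the second, the stated values satisfy $b_i-b_j=(\gamma_i^2-\gamma_j^2)/\Pi=y(h_i-h_j)$, so $x$ exists. Moreover $b_ib_j=(\gamma_i+\gamma_j)/\Pi$ and $b_1b_2b_3=1/\Pi$.
\end{proof}

We need two local conditions.

\begin{definition}
Let $k,k'\in\Q_p$. A number $s\in\Q_p$ is \emph{linked} for $k,k'$ if there are representations
\[
s^2+k=x^2+Dy^2\neq0,\qquad s^2+k'=x'^2+Dy'^2\neq0
\]
over $\Q_p$ such that $(s-x)(s-x')$ is a nonzero square.
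\end{definition}

This condition is invariant under rescaling. It is open in $(s,k,k')$, since a small change multiplies $s^2+k$ and $s^2+k'$ by squares of numbers close to $1$.

\begin{definition}
Let $J\subseteq\{1,\dots,5\}$ be nonempty. A number $t\in\Z_p$ is \emph{aligned on $J$} if $t+h_i\in N_p$ for all five $i$ and there are $c,\gamma_i\in\Q_p^\times$ and $s\in\Q_p$ with
\[
c\,(t+h_i)=s^2+D\gamma_i^2\qquad(i\in J).
\]
If $J=\{1,\dots,5\}$, we simply call $t$ \emph{aligned}.
\end{definition}

In this situation $c\in N_p$, and we obtain a frame for every triple in $J$.

\begin{lemma}\label{easylink}
If $k=D\gamma^2$ with $\gamma\in\Q_p^\times$, and if $s^2+k$ and $s^2+k'$ lie in $N_p$, then $s$ is linked for $k,k'$.
\end{lemma}
\begin{proof}
The conic $x^2+Dy^2=s^2+k$ contains $(s,\gamma)$. As $\gamma\neq0$, every $x$ near $s$ occurs on it, so $s-x$ takes values in every square class. The second conic has infinitely many points, hence one with $x'\neq s$.
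\end{proof}

\subsection{Split places and the place 2}

\begin{lemma}\label{splitplace}
If $p$ splits, then every $t\in\Z_p\setminus\{-h_1,\dots,-h_5\}$ is aligned.
\end{lemma}
\begin{proof}
Take $c=1$ and $s$ of large absolute value. As $-D$ is a square, so is $(t+h_i-s^2)/D$.
\end{proof}

This covers $p=2$ when $D\equiv7\bmod8$.

\begin{lemma}\label{place2}
If $D\equiv3\bmod8$ and all $t+h_i$ are odd, then $t\in\Z_2$ is aligned.
\end{lemma}
\begin{proof}
The prime $2$ is inert, so units lie in $N_2$. Take $s=1$ and $c=(1+D)/(t+h_1)$. Then $c(t+h_i)-1\equiv D\bmod8$.
\end{proof}

\subsection{Odd inert places}

\begin{lemma}\label{inertlink}
Let $p$ be odd and inert, and let $k,k'\in\Z_p$. Then some $s\in\Z_p$ is linked for $k,k'$.
\end{lemma}
\begin{proof}
We first show that if $s\in\Z_p$ and $B\in\Z_p^\times$, then on the conic $x^2+Dy^2=B$ the function $s-x$ takes values in both square classes of even valuation. The conic has $p+1$ points over $\F_p$, and all of them lift. If $B$ is a square, they have $(p+3)/2$ different $x$-coordinates. Otherwise they have $(p+1)/2$ different $x$-coordinates, and all have $y\neq0$. So either $s-x$ takes at least $(p+1)/2$ nonzero values modulo $p$, or there is a point with $x\equiv s$ and $y\not\equiv0$. The first case gives both classes. In the second, every $x\in s+p\Z_p$ occurs by Hensel's lemma.

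Hence $s$ is linked whenever $s^2+k$ and $s^2+k'$ are units. If $k,k'$ are units, take $s=0$. Otherwise let $p\mid k$, say. If $p\nmid1+k'$, take $s=1$. If $p\mid1+k'$, take the unit $s=\sqrt{p^2-k'}$ and $(x',y')=(p,0)$, and apply the first paragraph to $B=s^2+k$.
\end{proof}

\begin{lemma}\label{largeinert}
Let $p$ be a sufficiently large inert prime. If the $t+h_i$ are distinct and nonzero modulo $p$, then $t\in\Z_p$ is aligned.
\end{lemma}
\begin{proof}
By Weil's bound there are $p/32+O(\sqrt p)$ residues $c$ for which all five numbers $(c(t+h_i)-1)/D$ are nonzero squares modulo $p$. Take a nonzero one and $s=1$.
\end{proof}

\begin{lemma}\label{place3}
Let $3$ be inert and $e\in\{\pm1\}$. Assume that
\begin{itemize}
\item[a)] $h_1\equiv h_2\bmod3$ and $e=1$, or
\item[b)] $h_3\equiv h_1\not\equiv h_2\bmod3$.
\end{itemize}
Then there is a frame with $c\in\Z_3^\times$, $\gamma_i\in\Z_3$ and $\chi_3(\gamma_1+\gamma_3)\chi_3(\gamma_2+\gamma_3)=e$.
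\end{lemma}
\begin{proof}
We take $c=\delta D$ and $\gamma_i^2=\delta(t+h_i)$ for suitable $\delta=\pm1$ and $t\in\Z$. Congruences are modulo $3$ unless stated otherwise.

a) If $h_3\equiv h_1$, take $\delta=1$, $t=1-h_1$ and all $\gamma_i\equiv1$. Otherwise take $\delta\equiv h_1-h_3$ and $t=-h_3$. Then $\gamma_3=0$ and $\gamma_1,\gamma_2$ are units.

b) For $e=1$ take $\delta\equiv h_1-h_2$, $t=-h_2$, $\gamma_2=0$ and $\gamma_1\equiv\gamma_3\equiv1$. For $e=-1$ let $m:=v_3(h_3-h_1)$. If $m=1$, change the sign of $\gamma_1$ in the frame just found. If $m\geq2$, take $\delta\equiv h_2-h_1$. For $m=2$ one of $\pm\delta(h_3-h_1)$ is a square, and we take $t=-h_1$ or $t=-h_3$ accordingly. For $m\geq3$ take $t=9\delta-h_1$ and $\gamma_1\equiv\gamma_3\equiv3\bmod9$. In all three cases $v_3(\gamma_1+\gamma_3)=1$ and $\gamma_2+\gamma_3$ is a unit.
\end{proof}

\subsection{Ramified places}

\begin{lemma}\label{ramified}
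Let $p\mid D$, and let $t\in\Z_p$ be such that every $t+h_i$ is a square modulo $p$, possibly zero.
\begin{itemize}
\item[a)] If $p$ divides no $t+h_i$, or if $p>169$, then some element of $\Z_p$ is aligned.
\item[b)] If $p\equiv3\bmod4$ and $p\geq23$, then some element of $\Z_p$ is aligned on a set of four indices.
\end{itemize}
\end{lemma}
\begin{proof}
If $t+h_i$ is a nonzero square in $\Q_p$ for $i\in J$ and lies in $N_p$ for $i\notin J$, then $t$ is aligned on $J$, with $c=D$ and $s=0$. This settles the case where $p$ divides no $t+h_i$. If it divides only one of them, we move $t$ within its residue class to make that one equal to $p^2$. So assume that it divides at least two. Then the $h_i$ occupy at most four classes modulo $p$.

For distinct $a_1,\dots,a_r\in\F_p$ let
\[
\Sigma_r:=\sum_{x\in\F_p}\prod_{i=1}^r\Big(1+\leg{x+a_i}p\Big).
\]
The character sum of a separable monic polynomial is $0$ in degree $1$ and $-1$ in degree $2$. By Hasse's bound it is at least $-2\sqrt p$ in degree $3$ and at least $-1-2\sqrt p$ in degree $4$.

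a) We get $\Sigma_4\geq p-7-10\sqrt p>32$, while the terms $x=-a_i$ contribute at most $32$. So some translate of the $h_i$ consists of unit squares.

b) We get $\Sigma_3\geq p-3-2\sqrt p>4$. As $-1$ is a non-residue, at most one of the terms $x=-a_i$ is nonzero, and it is at most $4$. So we are done if the $h_i$ occupy at most three classes. Otherwise $p$ divides exactly two numbers $t+h_i$ and $t+h_j$. As $\chi_p(-1)=-1$, we can label them so that $h_j-h_i\in N_p$. For large $m$, the number $p^{2m}-h_i$ is then aligned on the complement of $\{j\}$.
\end{proof}

\section{Strong approximation on a torus}

Let $K=\Q(\sqrt\nu)$ be a real quadratic field with ring of integers $\OO$, and let $\OO_p:=\OO\otimes\Z_p$. Let $T$ and $T_p$ be the groups of elements of norm $1$ in $K$ and in $K\otimes\Q_p$.

\begin{lemma}\label{artin}
Let $R$ be a positive multiple of $4$ and of the discriminant of $K$. Let $\alpha\in\OO$ be coprime to $R$, with $\gcd(\Nm\alpha+1,R)=2$. Let $m_1,\dots,m_5$ be multiplicatively independent positive integers, and assume that $m_1$ is a quadratic non-residue modulo every large prime congruent to $-\Nm\alpha$ modulo $R$. Then there are infinitely many primes $\ell$ such that $\ell=-\Nm\pi$ for some $\pi\equiv\alpha\bmod R$ and $m_1,\dots,m_5$ generate $\F_\ell^\times$.
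\end{lemma}
\begin{proof}
We follow \cite{GM}. Changing $\alpha$ modulo $R$, we may assume $\Nm\alpha<0$. Let $E$ be the narrow ray class field of $K$ modulo $R$. It is Galois over $\Q$ and unramified outside $R$. Let $\mathcal P$ be the set of norms of the prime ideals of degree one in the narrow ray class of $(\alpha)$. Each $\ell\in\mathcal P$ equals $-\Nm\pi$ with $\pi\equiv\alpha\bmod R$, so $\gcd(\ell-1,R)=2$. The set $\mathcal P$ is defined by a Frobenius class in $\operatorname{Gal}(E/K)$, so Theorem \ref{murty} applies to it for the moduli coprime to $R$.

We sift the numbers $\ell-1$, for $\ell\in\mathcal P$ and $\ell\leq X$, by the primes below $X^{1/5}$ that do not divide $R$. At level $X^{9/20}$ the sifting parameter is $9/4>2$. Hence the linear sieve \cite[Chapter 12]{FI} gives $\gg X/\log^2X$ such $\ell$ for which $(\ell-1)/2$ has no prime factor below $X^{1/5}$.

For large $\ell$ of this kind, the group generated by the $m_i$ has odd index in $\F_\ell^\times$. If it is a proper subgroup, its order is therefore at most $Z:=X^{4/5}$. By the pigeonhole principle, $\ell$ then divides the numerator of a nonzero number $\prod m_i^{e_i}-1$ with $|e_i|\leq Z^{1/5}$. There are $O(Z)$ such numerators, each with $O(Z^{1/5})$ prime factors. This excludes only $O(X^{24/25})$ primes.
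\end{proof}

\begin{proposition}\label{torus}
Assume that $\nu/D$ is not a square, and let $\theta\in K^\times$. For each prime $p$ let $G_p\subseteq\Q_p^\times\times T_p$ be open and nonempty. Assume that for all but finitely many $p$:
\begin{itemize}
\item[a)] $(g,\eta)\in G_p$ whenever $g\in\Z_p^\times$ and $(g+\theta)\eta\in\OO_p$;
\item[b)] if $p$ splits in $F$, there is $\zeta_p\in T_p\cap\OO_p$ such that $(g,\zeta_p)$ and $(g,-\zeta_p)$ lie in $G_p$ whenever $v_p(g)\leq0$.
\end{itemize}
Then some $(g,\eta)\in\Q^\times\times T$ lies in every $G_p$.
\end{proposition}
\begin{proof}
Let $S$ be a finite set containing the exceptional primes, the prime divisors of $6D$, and the primes at which $\nu$ or $\theta$ is not a unit.

\emph{Step 1: the primes in $S$.} By Hilbert's Theorem 90, $T$ is dense in $\prod_{p\in S}T_p$. So there are $\eta_0\in T$ and $g_p\in\Q_p^\times$ with $(g_p,\eta_0)\in G_p$ for $p\in S$. Suppose $\eta_0\notin\OO_p$ for some $p\notin S$. Then $K\otimes\Q_p=\Q_p^2$, and exactly one component of $\eta_0$ is not integral. If $g_p$ is the corresponding component of $-\theta$, then $(g_p,\eta_0)\in G_p$ by a). We add these finitely many primes to $S$. Now $\eta_0$ is a unit outside $S$.

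Let $R$ be a power of $\prod_{p\in S}p$ that is divisible by $4D$ times the discriminant of $K$. We take it so large that, for $p\in S$, we have $(g,\eta)\in G_p$ whenever $g/g_p\equiv1$ and $\eta/\eta_0\equiv1\bmod R$. Lemma \ref{dirichlet} gives $g_0=\pm d/p_0$ with $g_0/g_p\equiv1\bmod R$ for $p\in S$.

\emph{Step 2: the denominators of $g$.} The fields $F$ and $\Q(\sqrt{-\nu})$ are different, and their conductors divide $R$. So there is a class modulo $R$ whose primes split in $F$ and satisfy $\leg{-\nu}p=-1$. The inverse class has the same property. Choose distinct primes $p_1,\dots,p_{10}\neq p_0$ alternately from these two classes, and put $m_i:=p_{2i-1}p_{2i}\equiv1\bmod R$. Let $\mathcal A:=\{p_0,\dots,p_{10}\}$.

Fix a unit $\varepsilon\in T\cap\OO$ of infinite order with $\varepsilon\equiv1\bmod R$. Each $T_p\cap\OO_p$ has an open subgroup isomorphic to $\Z_p$, and $\Z$ is dense in $\prod_{p\in\mathcal A}\Z_p$. Hence the closure of $\varepsilon^\Z$ in $\prod_{p\in\mathcal A}(T_p\cap\OO_p)$ is open. Let $P$ be a positive power of $\prod_{p\in\mathcal A}p$ such that this closure contains all elements congruent to $1$ modulo $P$.

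\emph{Step 3: the denominator of $\eta$.} The primes $p\in\mathcal A$ are unramified in $K$, so $\zeta_p/\eta_0=\bar\alpha_p/\alpha_p$ with $\alpha_p\in\OO_p^\times$. Replacing $(\zeta_{p_1},\alpha_{p_1})$ by $(-\zeta_{p_1},\sqrt\nu\,\alpha_{p_1})$ if necessary, we obtain
\[
\leg{-\Nm\alpha_{p_1}}{p_1}\leg{-\Nm\alpha_{p_2}}{p_2}=-1.
\]
Doubling $\alpha_p$ if necessary, we also obtain $\Nm\alpha_p\not\equiv-1\bmod p$, since $p\geq5$. Choose $\alpha\in\OO$ with $\alpha\equiv1\bmod R$ and $\alpha\equiv\alpha_p\bmod P\OO_p$ for $p\in\mathcal A$. Then $\gcd(\Nm\alpha+1,RP)=2$. For a prime $\ell\equiv-\Nm\alpha\bmod RP$, quadratic reciprocity gives $\leg{m_1}\ell=\leg\ell{m_1}=-1$.

Lemma \ref{artin}, with the modulus $RP$, therefore provides a prime $\ell=-\Nm\pi\notin S\cup\mathcal A$ with $\pi\equiv\alpha\bmod RP$ such that the $m_i$ generate $(\OO/\pi)^\times$. So there are $e_i\geq0$ with
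\[
g:=g_0\prod_{i=1}^5m_i^{-e_i}\equiv-\theta\bmod\pi.
\]

\emph{Step 4: the unit.} For $p\in\mathcal A$ we have $(g,\zeta_p)\in G_p$ by b), and $\eta_0\bar\pi/\pi\equiv\zeta_p\bmod P$. As the $G_p$ are open, Step 2 gives $j\in\Z$ such that $\eta:=\varepsilon^j\eta_0\bar\pi/\pi$ satisfies $(g,\eta)\in G_p$ for all $p\in\mathcal A$. The same holds for $p\in S$ by the choice of $R$. At every other prime, including $\ell$, the number $g$ is a unit and $(g+\theta)\eta$ is integral, so a) applies.
\end{proof}

\section{Norm values of two quadratic polynomials}

We first treat one even quartic. Let $L=\Q\oplus\Q\beta$, with $\beta^2\in\Q^\times$, be a quadratic \'etale algebra. A bar now denotes its conjugation. Put $L_p:=L\otimes\Q_p$ and $I(x+y\beta):=y$.

\begin{proposition}\label{quartic}
Let $\mu\in L^\times\setminus\Q$, and assume $\mu+\kappa=Dz^2$ with $\kappa\in\Q^\times$ and $z\in L^\times$. Let $V_p\subseteq\Q_p$ be open and nonempty, with $V_p=\Z_p$ for almost all $p$. Assume that for every non-split $p$ there are $y\in V_p$ and $x\in\Q_p$ with
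\begin{equation}\label{star}
x\neq y,\qquad y^2+\mu-x^2\in D\,L_p^{\times2}.
\end{equation}
Then there is $y\in\Q$, lying in every $V_p$, such that $\Nm_{L/\Q}(y^2+\mu)$ is a norm.
\end{proposition}
\begin{proof}
Let $S$ consist of the primes dividing $2D$, those with $V_p\neq\Z_p$, and those at which one of $\beta,z,\kappa,I(\mu)$ is not a unit. For a high power $\tau$ of $\prod_{p\in S}p$ put
\[
w:=\tfrac12(\tau+\kappa/\tau),\qquad\xi:=\tfrac12(\tau-\kappa/\tau),\qquad A:=w^2+\mu=\xi^2+Dz^2,\qquad\nu:=A\bar A.
\]
The number $w$ is an $S$-integer. As $\tau$ grows, $w$ tends to infinity at the real place and at every $p\in S$. The quartic $\Nm(X^2+\mu)$ is separable. So, using Theorem \ref{siegel}, we may assume that $w\xi\neq0$, that $\nu>0$, and that neither $\nu$ nor $\nu/D$ is a square.

We will solve
\begin{equation}\label{ansatz}
y^2+\mu=(y-gA)^2+DY^2
\end{equation}
with $y\in\Q$, $g\in\Q^\times$ and $Y\in L$. This suffices, since $y^2+\mu$ is then a norm from $L\otimes F$ to $L$.

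For non-split $p\in S$, take $y,x$ from (\ref{star}) and $g=(y-x)/w^2$. As $\tau$ grows, $y-gA\to x$ and $g^2\nu\to(y-x)^2$. Since $L_p^{\times2}$ is open, we can fix $\tau$ so that for all these $p$
\begin{equation}\label{localsol}
\text{(\ref{ansatz}) has a $p$-adic solution with $y\in V_p$, $g\neq0$ and $g^2\nu\neq w^2$.}
\end{equation}

\emph{The parametrization.} Equation (\ref{ansatz}) is equivalent to
\begin{equation}\label{ansatz2}
2gy+1=g^2A+(DY^2+w^2)/A.
\end{equation}
Substitute $Y=gAa+w\bar a$ with $a\in L$, and put $M:=A(1+Da^2)$. The equation becomes
\begin{equation}\label{ansatz3}
2gy+1=g^2M+2Dgw\,a\bar a+w^2\bar M/\nu.
\end{equation}
If $I(M)=0$, the right side is a scalar, so (\ref{ansatz3}) defines a solution $y=y(g,a)$. The condition $I(M)=0$ describes the conic
\[
\mathcal C:\quad\Phi(a):=I(Aa^2)=-I(\mu)/D.
\]
Here $\Phi$ is a binary quadratic form of discriminant $4\nu$. The conic has the rational point $a_0:=\bar z/\xi$, at which $M=\nu/\xi^2$.

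Let $K:=\Q(\sqrt\nu)$ act on $L$ by $\sqrt\nu*a:=\bar A\bar a$. This makes $L$ a one-dimensional $K$-vector space. We have $\Phi(\sqrt\nu*a)=-\nu\Phi(a)$ and $I(Aa\cdot\bar A\bar a)=0$, so $\Phi(\eta*a)=\Nm(\eta)\Phi(a)$. Hence $\eta\mapsto\eta*a_0$ identifies $T$ with $\mathcal C(\Q)$ and $T_p$ with $\mathcal C(\Q_p)$. With $\theta:=w/\sqrt\nu$, the substitution reads
\begin{equation}\label{Yform}
Y=A\cdot\big((g+\theta)*a\big).
\end{equation}
It remains to check the hypotheses of Proposition \ref{torus} for the open sets
\[
G_p:=\{(g,\eta)\in\Q_p^\times\times T_p\mid y(g,\eta*a_0)\in V_p\}.
\]

\emph{Condition a).} For almost all $p$, the element $A$ is a unit and $\OO_p*a_0=\Z_p[\beta]$. Then a) follows from (\ref{Yform}) and (\ref{ansatz2}).

\emph{Split primes.} Choose $\iota\in\Q_p$ with $D\iota^2=-1$. For $a=\pm\iota$ we have $M=0$, so $a\in\mathcal C(\Q_p)$ and
\[
y(g,\pm\iota)=-w-\frac1{2g}.
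\]
This takes every value except $-w$, so $G_p\neq\emptyset$. It also proves b), with $\zeta_p$ defined by $\zeta_p*a_0=\iota$.

\emph{Non-split primes in $S$.} Take the solution (\ref{localsol}). As $\Nm(g+\theta)=g^2-w^2/\nu\neq0$, its $Y$ has the form (\ref{Yform}) with $a\in L_p$. Applying $I$ to (\ref{ansatz3}) gives $(g^2-w^2/\nu)I(M)=0$. So $a\in\mathcal C(\Q_p)$ and $G_p\neq\emptyset$.

\emph{Inert primes outside $S$.} The element $A=\xi^2+Dz^2$ is a unit of $\Z_p[\beta]$. Indeed, it cannot vanish in a residue field $\F_p$, because $z$ is a unit and $-D$ is a non-residue. It cannot vanish in a residue field $\F_{p^2}$, because $I(A)=I(\mu)$ is a unit. So $\Phi$ is unimodular over $\Z_p$ and represents every unit. Thus $\mathcal C$ has a point $a\in\Z_p[\beta]$, and $y(1,a)\in\Z_p=V_p$.
\end{proof}

\begin{theorem}\label{twoquad}
Let $k\neq k'$ be rational numbers. Let $U_p\subseteq\Q_p$ be open and nonempty, with $U_p=\Z_p$ for almost all $p$. Assume that for every non-split $p$ some element of $U_p$ is linked for $k,k'$. Then there are infinitely many $s\in\Q$, lying in every $U_p$, such that $s^2+k$ and $s^2+k'$ are norms.
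\end{theorem}
\begin{proof}
It suffices to find one $s$, as we may delete finitely many points from $U_p$ at a split prime. By symmetry we may assume $k'\neq0$. Note that $s^2+k=(s-u)^2+Dy^2$ is equivalent to $2us=u^2-k+Dy^2$.

Let $S$ consist of the primes dividing $2D$ or a denominator of $k,k'$, and those with $U_p\neq\Z_p$. For $p\in S$ choose $s_p\in U_p$ with $s_p^2+k\neq0$, linked if $p$ is not split. We obtain $u_p\neq0$ and $y_p$, and for non-split $p$ also $u_p'$ and $y_p'$, with
\[
2u_ps_p=u_p^2-k+Dy_p^2,\qquad2u_p's_p=u_p'^2-k'+Dy_p'^2,\qquad u_p'/u_p\in\Q_p^{\times2}.
\]
Moving the points slightly on their conics, we arrange that $y_p\neq0$ and $u_p'^2+k'\neq0$. Lemma \ref{dirichlet} gives $u=\pm d/p_0$ close to all $u_p$. After a small change of $y_p$ we may assume $u_p=u$.

Let $\beta^2=-k'$ and put
\[
s(y):=\frac{u^2-k+Dy^2}{2u},\qquad\mu:=\frac{u^2-k-2u\beta}D,\qquad z:=\frac{u-\beta}D,\qquad\kappa:=\frac{k-k'}D.
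\]
Excluding finitely many $u$, we may assume $\mu,z\in L^\times$. We have $\mu+\kappa=Dz^2$ and
\[
y^2+\mu=\frac{2u}D\,(s(y)-\beta).
\]
Let $V_p:=\{y\in\Q_p\mid s(y)\in U_p\}$. This open set contains $y_p$ if $p\in S$, contains $u/\sqrt{-D}$ if $p=p_0$, and equals $\Z_p$ otherwise.

We check (\ref{star}). For inert $p\notin S$ take $y=(\kappa+1)/2$ and $x=(\kappa-1)/2$. For non-split $p\in S$ write $u_p'=u\rho^2$, and take $y=y_p$ and $x=\pm y_p'/\rho$ with $x\neq y$. Then
\[
y^2+\mu-x^2=\frac{2u_p'(s_p-\beta)-Dy_p'^2}{D\rho^2}=D\Big(\frac{u_p'-\beta}{D\rho}\Big)^2.
\]
Let $y\in\Q$ be given by Proposition \ref{quartic} and let $s:=s(y)$. Then both $s^2+k=(s-u)^2+Dy^2$ and $s^2+k'=(D/2u)^2\Nm(y^2+\mu)$ are norms.
\end{proof}

\section{The integral Hasse principle for five shifts}

\begin{theorem}\label{five}
Let $h_1<\dots<h_5$ be integers and let $S_0$ be a finite set of primes containing those dividing $2D$. Let $J\subseteq\{1,\dots,5\}$, and assume that $|J|=5$, or that $|J|=4$ and $3\in S_0$. For $p\in S_0$ let $\Omega_p\subseteq\Z_p$ be an open set containing a number $t_p$ that is aligned on $J$. Then there are infinitely many $t\in\Z$, lying in every $\Omega_p$, such that all five $t+h_i$ are norms.
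\end{theorem}
\begin{proof}
Put $\Omega_p:=\Z_p$ for $p\notin S_0$. By Lemma \ref{splitplace} we may assume that $3\in S_0$ unless $3$ is inert. Let $S:=S_0\cup\{3\}$.

\emph{Step 1: choice of the triple.} Let $c_p,s_p,\gamma_{i,p}$ be the data aligning $t_p$. For distinct $i,j\in J$ put
\[
e_{ij}:=\prod_{p\in S_0}\chi_p(\gamma_{i,p}+\gamma_{j,p}).
\]

\textbf{Claim.} There are distinct $i,j,l\in J$ with $i,j<l$, and frames for $h_i,h_j,h_l$ at all $p\in S$, such that
\[
\prod_{p\in S}\chi_p(\gamma_{i,p}+\gamma_{l,p})=\prod_{p\in S}\chi_p(\gamma_{j,p}+\gamma_{l,p}).
\]
For $p\in S_0$ these are the given frames. If $3\notin S_0$, the frame at $3$ comes from Lemma \ref{place3}.

\emph{Proof.} If $3\in S_0$, let $l:=\max J$. There are at least three signs $e_{il}$, so two of them agree.

Let $3\notin S_0$. If $h_l\equiv h_i\not\equiv h_j\bmod3$ for some $i,j<l$, apply Lemma \ref{place3} b) with $e=e_{il}e_{jl}$. Otherwise each $h_l$ is congruent modulo $3$ to all or to none of the smaller shifts. This forces $h_1\equiv h_2\equiv h_3\bmod3$. Indeed, this is clear if $h_4$ or $h_5$ is congruent to all smaller shifts. If not, each of these two is alone in its class, and only one class is left. Two of $e_{14},e_{24},e_{34}$ agree, and we apply Lemma \ref{place3} a) with $l=4$. This proves the claim.

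Renumber the shifts so that $(i,j,l)=(1,2,3)$ and $4\in J$. From the original order we retain only $h_3>h_1,h_2$. Put $E_{ij}:=\prod_{p\in S}\chi_p(\gamma_{i,p}+\gamma_{j,p})$, so that $E_{13}=E_{23}$.

For each $p\in S$ the local frame has $c_p\in N_p$, and it admits some $s$ that is linked for $k_4,k_5$ and satisfies $t(s)\in\Omega_p$. For $p\in S_0$ this is $s_p$, by Lemma \ref{easylink}, since $k_4=D\gamma_{4,p}^2$. For $3\notin S_0$ it follows from Lemma \ref{inertlink}. These properties persist under rescaling and under small changes of the frame.

\emph{Step 2: a global frame.} For $p\in S$ let $(x_p,y_p)$ be the pair attached to the local frame by Lemma \ref{param}. For each of the four linear forms $b=y,b_1,b_2,b_3$, put $\sigma(b):=\prod_{p\in S}\chi_p(b(x_p,y_p))$. As $c_p,D\in N_p$, we have
\[
\sigma(b_1)=E_{23}=E_{13}=\sigma(b_2),\qquad\sigma(b_3)=E_{12}=E_{12}E_{13}E_{23}=\sigma(y).
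\]
There is a real point at which each $b$ has the sign $\sigma(b)$. Take $y=E_{12}$, and take $x/y$ large if $E_{13}=E_{12}$, or slightly greater than $-h_3$ if not.

Multiplying all $(x_p,y_p)$ by the square of a suitable $S$-unit, we may assume that they are integral. This rescales the frames and preserves the signs. Choose $(x_0,y_0)\in\Z^2$ close to all of them, and let $R$ be a high power of $\prod_{p\in S}p$. Let $d(b)$ be the largest divisor of $b(x_0,y_0)$ composed of primes in $S$. Theorem \ref{greentao} applies to the four polynomials
\[
\sigma(b)\,b(x_0+RX,y_0+RY)/d(b),
\]
because their values are units at $S$, and four lines do not cover $\F_p^2$ for $p\geq5$. We obtain $(x,y)\in\Z^2$, close to all $(x_p,y_p)$, with $b(x,y)=\sigma(b)d(b)q_b$ for primes $q_b\notin S$.

By construction $\prod_{v\in S\cup\{\infty\}}\chi_v(b(x,y))=1$. Reciprocity gives $\chi_{q_b}(b(x,y))=1$, so each $q_b$ splits. Consider the frame over $\Q$ attached to $(x,y)$. Its constant $c=Dyb_1b_2b_3$ is positive, lies in $N_p$ for $p\in S$, and is a unit at all inert primes outside $S$. Hence $c$ is a norm.

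\emph{Step 3: the last two shifts.} Let $U_p:=\{s\in\Q_p\mid t(s)\in\Omega_p\}$. It is open and equals $\Z_p$ for almost all $p$. For $p\in S$ it contains a number linked for $k_4,k_5$, by Step 1. For inert $p\notin S$ the same follows from Lemma \ref{inertlink}, as $c$ is a unit and the $\gamma_i$ are integral. For split $p\notin S$ it contains $\gamma_1\sqrt{-D}$.

Theorem \ref{twoquad} now gives infinitely many $s\in\Q$, lying in every $U_p$, such that $s^2+k_4$ and $s^2+k_5$ are norms. Then $t(s)\in\Z$, and all five $t(s)+h_i$ are norms by (\ref{subst}).
\end{proof}

We pass from norms to values of $f$ by a classical argument from genus theory. Let $f$ be positive definite of discriminant $-D$. Its positive values are the norms of the integral ideals in one ideal class of $F$, and every class contains infinitely many split prime ideals (see \cite{Cox}). Fix a prime $\lambda\nmid6D$ represented by $f$. It splits. We may assume that $f$ has leading coefficient $\lambda$, so that
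\begin{equation}\label{complete}
4\lambda f(x,y)=(2\lambda x+By)^2+Dy^2
\end{equation}
for an integer $B$. Call a set of split primes \emph{full} if it consists of distinct primes $p_C=\mathfrak p_C\bar{\mathfrak p}_C$ with $\mathfrak p_C\in C$, one for each ideal class $C$.

\begin{lemma}\label{genus}
Let $m>0$ be an integer divisible by all primes of a full set. If $\lambda m$ is a norm, then $f$ represents $m$.
\end{lemma}
\begin{proof}
Inert primes divide $m$ to even powers. So there is an integral ideal $\mathfrak a$ of norm $m$ that is divisible by every $\bar{\mathfrak p}_C$. Let $\mathfrak l$ be an ideal of norm $\lambda$ in the class of $f$, and write $m/\lambda=\Nm\omega$ with $\omega\in F$. The fractional ideal $\omega\mathfrak l/\mathfrak a$ has norm $1$, so it has the form $\mathfrak b/\bar{\mathfrak b}$. If $C$ is the class of $\mathfrak b$, then $\mathfrak a\mathfrak p_C/\bar{\mathfrak p}_C$ is an integral ideal of norm $m$ in the class of $\mathfrak l$.
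\end{proof}

\begin{corollary}[cf.\ Theorems \ref{main1} and \ref{main2}]\label{final}
Under the assumptions of Theorem \ref{main1} or of Theorem \ref{main2}, there are infinitely many $n$ such that $n+h_1,\dots,n+h_5$ are consecutive values of $f$.
\end{corollary}
\begin{proof}
We apply Theorem \ref{five} to the shifts $\lambda h_i$.

For $p\mid D$, the hypothesis of Lemma \ref{ramified} holds by (\ref{complete}). In Theorem \ref{main1} a) and in Theorem \ref{main2}, part a) of that lemma gives an aligned number, and we take $J=\{1,\dots,5\}$. In Theorem \ref{main1} b) there is only one ramified prime, and part b) gives a set $J$ of four indices. In this case $3$ splits, and we include it in $S_0$ by Lemma \ref{splitplace}. At $p=2$ we use Lemma \ref{splitplace} or Lemma \ref{place2}. For all these primes let $\Omega_p:=\Z_p$.

We add the following further primes to $S_0$, all distinct.
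\begin{itemize}
\item The prime $\lambda$, with $\Omega_\lambda:=\lambda\Z_\lambda$.
\item For each $i$, a full set of primes $p$, with $\Omega_p:=-\lambda h_i+p\Z_p$.
\item For each integer $j\in[h_1,h_5]$ other than the $h_i$, a large inert prime $p$, with $\Omega_p:=\lambda(p-j)+p^2\Z_p$.
\end{itemize}
These sets contain aligned numbers by Lemmas \ref{splitplace} and \ref{largeinert}.

Theorem \ref{five} gives infinitely many integers $t=\lambda n$ such that every $\lambda(n+h_i)$ is a nonzero norm. By Lemma \ref{genus}, $f$ represents each $n+h_i$. Each remaining $n+j$ is divisible exactly once by an inert prime, so it is not a value of $f$.
\end{proof}

\begin{remark}\label{smaller}
In the proof of Theorem \ref{main1}, admissibility was used only modulo the primes dividing $D$. Given an admissible set of fewer than five shifts, we may therefore add shifts congruent to $h_1$ modulo $D$. So the forms of Theorem \ref{main1} satisfy the qualitative $k$-tuples conjecture for every $k\leq5$.
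\end{remark}

\end{document}
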